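\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}

\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\IC}{\mathbf{C}}
\newcommand{\IZ}{\mathbf{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ocN}{\overline{\mathcal{N}}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\title[Hyperbolic spectra]{On the borders of spectra of convolution operators on hyperbolic groups}
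\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on every word hyperbolic group the border of the spectrum of a finitely supported convolution operator, normal or not, lies in the support of its Brown measure. The Fuglede--Kadison determinant, the Brown measure and the spectral radius depend continuously on the coefficients. The proofs rest on a locally uniform bound for small singular values. In contrast, there is a hyperbolic group for which no algorithm decides whether a given point belongs to the spectrum.
\end{abstract}

\maketitle

\section{Introduction}

The spectrum of a non-normal convolution operator on a discrete group, such as the transition operator of a non-symmetric random walk, is hard to locate. For sums of free operators Lehner \cite{Le} computed its border by combining an explicit formula for the resolvent with the Haagerup inequality. That inequality holds on all word hyperbolic groups, but no such formula is known for them, not even for surface groups. Our aim is to determine the border without one. We begin with the terminology.

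\begin{Definition}
Let $\Gamma$ be a word hyperbolic group with word length $|x|$ and spheres $S_n=\{x:|x|=n\}$. For a function $f$ on $\Gamma$ with values in a Hilbert space, let $b_n(f)$ be the $\ell^2$-norm of its restriction to $S_n$, and put
\[
|f|_t^2=\sum_n e^{2tn}\,b_n(f)^2\qquad(t\in\mathbf R).
\]
We write $\cE$ for the convolution algebra of scalar functions with $|f|_t<\infty$ for some $t>0$. Then $\IC\Gamma\subseteq\cE\subseteq C^*_r(\Gamma)$.

For $a\in M_k(C_r^*(\Gamma))$ let $\sigma(a)$ be the spectrum, $\rho(a)$ the spectral radius and $\tau(a)=\Tr a(e)$ the trace. The \emph{Fuglede--Kadison determinant} is $\Delta(a)=\exp\tau(\log|a|)$; it vanishes if $a$ has a kernel. The \emph{Brown measure} \cite{Br} is the probability measure $\mu_a$ on $\sigma(a)$ such that
\[
\log\Delta(a-\lambda)=k\int\log|\zeta-\lambda|\,d\mu_a(\zeta)\qquad(\lambda\in\IC).
\]
\end{Definition}

For normal $a$ this is the spectral measure, and its support is $\sigma(a)$. In \cite{Le} it is suggested as a substitute in the non-normal case; see \cite{HL,BL} for computations. In general, however, it may miss the border of the spectrum, even on a group with rapid decay (Example~\ref{ex:heis}). We show that hyperbolicity rules this out.

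\begin{Theorem}\label{thm:main}
Let $\Gamma$ be word hyperbolic, $t>0$, and let $a$ be a $k\times k$ matrix with $|a|_t<\infty$, for instance $a\in M_k(\IC\Gamma)$.
\begin{enumerate}[(i)]
\item $\partial\sigma(a)\subseteq\supp\mu_a$. In particular $\rho(a)=\max\{|\lambda|:\lambda\in\supp\mu_a\}$.
\item Each component of $\IC\setminus\supp\mu_a$ is either contained in $\sigma(a)$ or disjoint from it. The latter holds if and only if $a-\lambda$ has an inverse in $L^2(\tau)$ for one point $\lambda$ of the component.
\item If $|a_n-a|_t\to0$, then $\Delta(a_n)\to\Delta(a)$, $\mu_{a_n}\to\mu_a$ weakly, and $\rho(a_n)\to\rho(a)$. Moreover $\dist(\lambda,\sigma(a_n))\to\dist(\lambda,\sigma(a))$ for every $\lambda$ which is not interior to $\sigma(a)$.
\item Suppose that $\rho(a)>0$ and that $a$ has no $\ell^2$-eigenvalue of modulus $\rho(a)$. Then there are $C$ and $N$ such that
\[
\rho(a')^n\le\norm{a'^n}\le Cn^N\rho(a')^n\qquad(n\ge1)
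\]
for all $a'$ in a $|\cdot|_t$-neighbourhood of $a$, and $\rho$ is H\"older continuous there.
\end{enumerate}
\end{Theorem}

The closest earlier results concern free variables. Miyagawa \cite{Mi} showed that square integrable rational functions in free semicirculars or Haar unitaries are bounded. Collins, Kitagawa, Miyagawa, Yuan and Zhong \cite{CKMYZ} proved that $\sigma(a)=\supp\mu_a$ for scalar polynomials in free semicirculars. They use a finite dimensional Dyson equation and a holomorphic deformation of the variables. Neither tool is available here, since $\Gamma$ may be one-ended and may have property (T). The first assertion of (iii) answers, for hyperbolic groups, L\"uck's question on the continuity of the determinant \cite{Lu}.

We do not decide whether the first alternative in (ii) ever occurs. Thus we obtain $\sigma(a)=\supp\mu_a$ when the support has connected complement or the spectrum has no interior, and in general only up to holes of the support. The constants in (iv) are not effective.

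The plan is the following.

Section~\ref{sec:L2} contains a commutator estimate and extends the $L^2$-criterion of \cite{Le} to hyperbolic groups.

Section~\ref{sec:div} proves a division theorem. It builds on the variational method of Bunina, Miasnikov and Muliarchyk \cite{BMM}.

Section~\ref{sec:small} is the core of the paper. There we bound the spectral measure of $|a|$ near zero, uniformly under perturbation of $a$.

Section~\ref{sec:border} deduces Theorem~\ref{thm:main}.

Section~\ref{sec:ex} collects examples, among them the undecidability result.

\section{Square integrable resolvents}\label{sec:L2}

\subsection{Convolution}
By a \emph{matrix} we mean a function $A$ on $\Gamma$ whose values are Hilbert--Schmidt matrices of finite or countable size. Pointwise norms $|A(x)|$ are Hilbert--Schmidt norms. We identify $A$ with the operator
\[
(Af)(x)=\sum_y A(x^{-1}y)f(y),
\]
which commutes with left translations. Let $\delta_e$ be the function equal to the identity matrix at $e$ and to $0$ elsewhere. The \emph{columns} of $A$ are the columns of the function $A\delta_e$. A vector valued function is identified with the one-column matrix of which it is the column. We write $\norm{A}$ for the operator norm and $\norm{A}_p=\tau(|A|^p)^{1/p}$, so that $\norm{A}_2=|A|_0$. Kernels and ranges are taken in $\ell^2$. An injective $k\times k$ matrix has dense range.

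The Haagerup inequality for hyperbolic groups (\cite{dH}, see also \cite[Lemma~3.1]{BMM}) reads
\begin{equation}\label{eq:haag}
\norm{A}\le C\sum_n(1+n)\,b_n(A).
\end{equation}
It implies that for $|s|<t$
\begin{equation}\label{eq:mult}
|Af|_s\le C|A|_t|f|_s,\qquad |Af|_s\le C|A|_s|f|_t .
\end{equation}
Let $\cS\supseteq\cE$ be the algebra of functions for which $b_n(f)$ decays faster than every power of $n$. Then $M_k(\cS)$ is closed under inversion in $M_k(C_r^*(\Gamma))$ \cite{Jo}.

The algebra $M_k(\cE)$ is closed under inversion and holomorphic functional calculus, by the Combes--Thomas argument. Indeed, if $\ell(x)=\min(|x|,R)$ and $0<s\le t/2$, then \eqref{eq:haag} gives $\norm{e^{s\ell}Ae^{-s\ell}-A}\le Cs|A|_t$ uniformly in $R$. Hence $|A^{-1}|_s\le2\sqrt k\norm{A^{-1}}$ as soon as $Cs|A|_t\norm{A^{-1}}\le\frac12$.

\subsection{Cutoffs}
Let $d(x,y)=|x^{-1}y|$. Let $(x|y)_v$ be the Gromov product at $v$, with $(x|y)=(x|y)_e$, and let $\delta$ be the hyperbolicity constant. We write $|f|_{t,v}$ for the norm with weight $e^{td(v,x)}$ in place of $e^{t|x|}$. There are $\eps>0$ and a totally bounded metric $d_\eps$ on $\Gamma$ with
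\[
\tfrac12e^{-\eps(x|y)}\le d_\eps(x,y)\le e^{-\eps(x|y)}\qquad(x\ne y),
\]
see the proof of \cite[Lemma~3.2]{BMM}. A \emph{cutoff} is a $d_\eps$-Lipschitz function $\Gamma\to[0,1]$. Translates of cutoffs are cutoffs. From now on we assume $0<t\le\eps/2$, which is no loss for Theorem~\ref{thm:main}.

The \emph{shadows} are the sets $U_v(D)=\{x:(e|x)_v\le D\}$. If $v,v'\in S_n$ and $U_v(D)$ meets $U_{v'}(D)$, then $(v|v')\ge n-D-\delta$, so $d(v,v')\le2D+2\delta$. Hence the shadows of the points of $S_n$ have bounded overlap, uniformly in $n$. Call a family of cutoffs $(\chi_v)_{v\in S_n}$ \emph{admissible}, with constant $D$, if
\[
\supp\chi_v\subseteq U_v(D),\qquad|\chi_v(x)-\chi_v(y)|\le De^{-\eps(x|y)_v}.
\]
The next lemma is a version, summed over a sphere, of estimates in \cite[\S5]{BMM}.

\begin{Lemma}\label{lem:comm}
Put $\beta_n(f)^2=\sum_me^{-t|m-n|}b_m(f)^2$. For an admissible family,
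\[
\sum_{v\in S_n}\bigl|[A,\chi_v]f\bigr|_{t,v}^2\le C\,|A|_t^2\,\beta_n(f)^2,
\]
where $C$ depends only on $\Gamma$, $t$ and $D$. In particular $|[A,\chi]f|_t\le C_\chi|A|_t|f|_{-t/2}$ for every cutoff $\chi$.
\end{Lemma}

\begin{proof}
Replace $f$ by its pointwise norm, and put $\tilde A(g)=e^{t|g|}|A(g)|$ and $U_v=U_v(D)$. The difference $\chi_v(x)-\chi_v(y)$ vanishes unless $x$ or $y$ lies in $U_v$. Its modulus is at most $De^{t(d(x,y)-d(v,x)-d(v,y))}$. Therefore
\[
e^{td(v,\cdot)}\bigl|[A,\chi_v]f\bigr|\le D\sum_{j\ge0}e^{-tj}\Bigl(\tilde A(f1_{vS_j\cap U_v})+1_{U_v}\tilde A(f1_{vS_j})\Bigr)
\]
pointwise. If $h$ is supported in a ball of radius $2j$, then \eqref{eq:haag}, applied to a translate of $h$, gives $\norm{\tilde Ah}_2^2\le C(1+j)^3|A|_t^2\norm{h}_2^2$.

Fix $j$. By bounded overlap, the squared $\ell^2$-norms of the first terms add up, over $v\in S_n$, to at most
\begin{equation}\label{eq:j}
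C(1+j)^3|A|_t^2\sum_{|m-n|\le j}b_m(f)^2\le C(1+j)^3e^{tj}|A|_t^2\beta_n(f)^2 .
\end{equation}
For the second terms, let $w$ be the point of length $\max(n-j,0)$ on a geodesic from $e$ to $v$. By hyperbolicity $vS_j$ is contained in
\[
Y_w=\{y\in U_w(\delta): d(w,y)\le2j,\ \bigl||y|-n\bigr|\le j\}.
\]
Replace $vS_j$ by $Y_w$. Sum first over the $v$ with a given $w$ and then over $w$, using bounded overlap both times. This gives \eqref{eq:j} again, and Minkowski's inequality in $j$ finishes the proof. The last assertion is the case $n=0$.
\end{proof}

As in \cite{BMM}, finitely many cutoffs separate the ends of all geodesics through $e$. For each $z$ in a finite $\frac1{32}$-net of $(\Gamma,d_\eps)$, choose a cutoff $\phi_z$ which is $0$ where $d_\eps(z,\cdot)\le\frac18$ and $1$ where $d_\eps(z,\cdot)\ge\frac14$. Let $\Phi$ consist of all $\phi_z$ and $1-\phi_z$. If $v$ lies on a geodesic from $e$ to $y\neq e$, then $d_\eps(v^{-1},v^{-1}y)\ge\frac12$. So some $\phi\in\Phi$ satisfies
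\begin{equation}\label{eq:sep}
d_\eps(v^{-1},\supp\phi)\ge\tfrac1{16},\qquad d_\eps(v^{-1}y,\supp(1-\phi))\ge\tfrac1{16}.
\end{equation}
For $\phi\in\Phi$ and $v\in\Gamma$, put $\phi^v=\phi(v^{-1}\cdot)$ if the first of these inequalities holds, and $\phi^v=0$ otherwise. The families $(\phi^v)_{v\in S_n}$ are admissible with a fixed constant, and $\phi^v(e)=0$. If $|y|\ge n\ge1$, then $\phi^v(y)=1$ for some $\phi\in\Phi$ and $v\in S_n$.

\subsection{The criterion}

\begin{Lemma}\label{lem:decay}
Let $a$ be a $k\times k$ matrix with $|a|_t<\infty$, and let $\mathcal F$ be $\cS^k$ or $\ell^2(\Gamma)^k$. Suppose that $\norm{f}_2\le K|af|_t$ for all $f\in\mathcal F$. Then there are $s>0$ and $C$ such that $|f|_s\le C|af|_t$ for all $f\in\mathcal F$.
\end{Lemma}

\begin{proof}
Let $|af|_t=1$ and $b_m=b_m(f)$. By translation the hypothesis holds for each norm $|\cdot|_{t,v}$. Apply it to $\phi^vf$ and use $a\phi^vf=[a,\phi^v]f+\phi^vaf$. For $n\ge1$ Lemma~\ref{lem:comm} gives
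\[
\sum_{m\ge n}b_m^2\le\sum_{\phi\in\Phi}\sum_{v\in S_n}\norm{\phi^vf}_2^2\le C\bigl(\beta_n(f)^2+e^{-2tn}\bigr).
\]
Multiply by $\omega_n=e^{2s\min(n,R)}$, where $0<s\le t/4$, and sum over $n$. For every $J\ge1$ we get
\[
Je^{-2sJ}\sum_{m\ge J}\omega_mb_m^2\le C_1\Bigl(1+\sum_m\omega_mb_m^2\Bigr),
\]
with $C_1$ independent of $s$, $R$ and $J$. Take $J\ge6C_1$ and $s\le1/(2J)$. Then $\sum_{m\ge J}\omega_mb_m^2\le1+\sum_{m<J}\omega_mb_m^2\le1+3K^2$. Now let $R\to\infty$.
\end{proof}

\begin{Corollary}\label{cor:L2}
If $a\in M_k(\cE)$ has an inverse in $L^2(\tau)$, then this inverse is bounded.
\end{Corollary}

\begin{proof}
For $f\in\ell^2(\Gamma)^k$ we have $\norm f_2\le\norm{a^{-1}}_2\norm{af}\le C|af|_t$. By Lemma~\ref{lem:decay} the columns of $a^{-1}$ lie in $\cE^k$.
\end{proof}

\section{Division}\label{sec:div}

In their proof of the Atiyah conjecture for torsion-free hyperbolic groups, Bunina, Miasnikov and Muliarchyk \cite{BMM} select an operator with prescribed kernel by maximizing a determinant, much as in Lewis's lemma from Banach space theory. They then count geodesic cuts to show that its range projection decays rapidly. Steps 1 and 2 below are adaptations of these two arguments. We have to apply them to spaces of functions which are dense in $\ell^2$, and so are not described by a kernel.

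Let $\cL_t$ be the Hilbert space of functions $f:\Gamma\to\IC^k$ with $|f|_t<\infty$. A matrix $T$ is \emph{over} a subspace $\cN\subseteq\cL_t$ if its columns lie in $\cN$ and $|T|_t<\infty$. It is \emph{finite} if it has finitely many columns. Let $P_T$ be the projection onto $(\ker T)^\perp$. By polar decomposition $\tau(P_T)\le k$, with equality if $T$ has dense range.

\begin{Definition}
A \emph{stable module} is a translation invariant subspace $\cN\subseteq\cL_t$, not necessarily closed, with the following two properties.
\begin{enumerate}[(a)]
\item There is an injective $k\times k$ matrix over $\cN$.
\item If $T$ is a finite matrix over $\cN$ with dense range, $\xi\in\ker T$, and $\chi$ is a cutoff, then $[T,\chi]\xi\in\cN$.
\end{enumerate}
\end{Definition}

\begin{Proposition}\label{prop:gen}
Let $\cN$ be a stable module. There is a finite matrix $T$ over $\cN$ with dense range such that $P_T$ has entries in $\cS$, and every $u\in\cN$ can be written $u=Tw$, where $w$ has entries in $\cS$ and $\norm w_2\le C|u|_t$.
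\end{Proposition}

We need a simple fact about projections.

\begin{Lemma}\label{lem:proj}
Let $T_n$ and $T$ have $k$ rows, let $\norm{T_n-T}\to0$, and let $T$ have dense range. Then $P_{T_n}\to P_T$ strongly.
\end{Lemma}

\begin{proof}
Write $P_n$ and $P$ for these projections. Let $Q$ be the spectral projection of $|T|$ for $(\theta,\infty)$. Then $\norm{Q(1-P_n)}_2\le\sqrt k\,\norm{T-T_n}/\theta$, and $\norm{P-Q}_2\to0$ as $\theta\to0$. Since $\tau(P_n)\le\tau(P)$, it follows that $\norm{P-P_n}_2^2\le2\norm{P(1-P_n)}_2^2\to0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gen}]
Property (b) passes to the closure $\ocN$ in $\cL_t$, even for infinite $T$. To see this, let $a$ be as in (a). Approximate $(0,T)$ in $|\cdot|_t$ by matrices $T_j'=(a/j,T_j)$ over $\cN$ with finitely many nonzero columns. By Lemmas~\ref{lem:proj} and \ref{lem:comm}, the elements $[T_j',\chi](1-P_{T_j'})(0,\xi)$ of $\cN$ converge to $[T,\chi]\xi$.

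Call a matrix $T$ over $\ocN$ a \emph{$K$-generator} if $|T|_t\le K$ and every $u\in\ocN$ equals $Tw$ for some $w\in\ell^2$ with $\norm w_2\le K|u|_t$. Such a $T$ has dense range by (a).

\emph{Step 1. A $\sqrt k$-generator exists.}
Let $\mathcal C$ be the set of all $TT^*$ with $T$ over $\ocN$ and $|T|_t\le1$. The operator $TT^*$ is a linear function of the positive operator $\sum_iu_i\otimes u_i^*$ on the Hilbert space $\ocN$, where the $u_i$ are the columns of $T$. These positive operators are exactly those of trace at most $1$, and they form a weak* compact convex set.

By \eqref{eq:haag}, truncating $T$ to the ball of radius $R$ changes $TT^*$ by $O(e^{-tR/2})$ in norm. After truncation the linear function depends on finitely many matrix entries. It is therefore weak*-to-norm continuous, and $\mathcal C$ is convex and norm compact.

For $\theta>0$ let $X_\theta$ maximize $\tau(\log(X+\theta))$ on $\mathcal C$. Let $u\in\ocN$ with $|u|_t=1$. Differentiation along the segment from $X_\theta$ to $uu^*$ gives, for $\theta'\ge\theta$,
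\[
\langle(X_\theta+\theta')^{-1}u,u\rangle\le\tau\bigl((X_\theta+\theta)^{-1}uu^*\bigr)\le\tau\bigl((X_\theta+\theta)^{-1}X_\theta\bigr)\le k .
\]
Let $TT^*$ be a limit point of $X_\theta$ as $\theta\to0$. Then $\langle(TT^*+\theta')^{-1}u,u\rangle\le k$ for all $\theta'>0$. This means that $u=Tw$ with $\norm w_2^2\le k$.

\emph{Step 2. If $T$ is a $K$-generator, then $b_n(P_T)\le C_{K,p}(1+n)^{-p}$ for every $p$.}
Let $P=P_T$. If $T\xi\in\ocN$, then $\norm{P\xi}_2\le K|T\xi|_{t,v}$ for every $v$, by translation invariance. Since $\phi^v\delta_e=0$, we have
\[
T\phi^vP\delta_e=-[T,\phi^v](1-P)\delta_e=\phi^vT\delta_e+[T,\phi^v]P\delta_e .
\]
The middle expression shows that the columns of this function lie in $\ocN$. Put
\[
c_{n,N}=\sum_{\phi\in\Phi}\sum_{v\in S_n}b_N(P\phi^vP\delta_e)^2 .
\]
The last expression and Lemma~\ref{lem:comm} give
\begin{equation}\label{eq:c}
\sum_Nc_{n,N}\le C_K\bigl(e^{-2tn}+\beta_n(P)^2\bigr).
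\end{equation}

Let $|y|=N$ and $0<n<N$. Take $v\in S_n$ on a geodesic from $e$ to $y$, take $\phi$ as in \eqref{eq:sep}, and put $v'=y^{-1}v\in S_{N-n}$. Write $P=P\phi^vP+P(1-\phi^v)P$. Translating the second term by $y^{-1}$, we find
\[
(P\delta_e)(y)=(P\phi^vP\delta_e)(y)+\bigl((P(1-\phi)^{v'}P\delta_e)(y^{-1})\bigr)^* .
\]
Hence $b_N(P)^2\le2c_{n,N}+2c_{N-n,N}$. For $N\ge3$ we sum over the values $N/3\le n\le2N/3$, of which there are at least $N/4$. With \eqref{eq:c} this yields
\[
\sum_{N\ge3}N^{p+1}b_N(P)^2\le16\sum_n(3n)^p\sum_Nc_{n,N}\le C_{K,p}\Bigl(1+\sum_m(1+m)^pb_m(P)^2\Bigr).
\]
Since $\sum b_m(P)^2=\tau(P)=k$, the claim follows by induction on $p$.

\emph{Step 3. Adding columns.}
Let $T$ be a $K$-generator, and let $U$ be over $\ocN$ with $|U|_t\le\gamma\le1$. Then $(T,U)$ is a $(K+1)$-generator. Write $P'=P_{(T,U)}$ as a $2\times2$ block matrix. Its corner $P'_{22}$ is the increasing limit of $U^*(TT^*+UU^*+\theta)^{-1}U$ as $\theta\to0$. Thus
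\[
\norm{P_{22}'}_2^2\le\tau(P'_{22})\le\sup_\theta\tau\bigl(U^*(TT^*+\theta)^{-1}U\bigr)\le K^2\gamma^2 .
\]
By Step 2 and \eqref{eq:haag},
\[
\norm{P'_{22}}\le C\sum_n(1+n)\min\bigl(K\gamma,C_{K+1,3}(1+n)^{-3}\bigr)\le\tfrac12
\]
if $\gamma=\gamma(K)$ is small enough. Then $UU^*\le\frac12(TT^*+UU^*)$, that is, $UU^*\le TT^*$.

\emph{Step 4. Conclusion.}
Let $T_1$ be the generator of Step 1. Choose $T$ over $\cN$, with finitely many nonzero columns, such that $2|T_1-T|_t\le\gamma(\sqrt k)$. By Step 3, $\norm{(T_1-T)^*y}_2\le\frac12\norm{T_1^*y}_2$ for all $y$. Hence $T_1T_1^*\le4TT^*$, and $T$ is a $2\sqrt k$-generator. We discard its zero columns. By Step 2, $P_T$ has entries in $\cS$.

Now apply Step 3 to $T$ and a single column $u$ with $|u|_t=\gamma(2\sqrt k)$. From $(T,u)(1-P')=0$ we get $u=Tw$ with $w=P'_{12}(1-P'_{22})^{-1}$. This $w$ has norm at most $2$, and its entries lie in $\cS$ by Step 2.
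\end{proof}

\begin{Corollary}\label{cor:div}
Let $a$ be an injective $k\times k$ matrix with $|a|_t<\infty$. There are $s>0$ and $C$ such that $|f|_s\le C|af|_t$ for all $f\in\cS^k$.
\end{Corollary}

\begin{proof}
We claim that $\cN=\cL_t\cap a\cS^k$ is a stable module. A finite matrix over $\cN$ has the form $T=aF$, where $F$ has entries in $\cS$. If $\xi\in\ker T=\ker F$, then $[T,\chi]\xi=a[F,\chi]\xi$. This function lies in $\cL_t$ by Lemma~\ref{lem:comm}. Since $|x|\le d(x,y)+(x|y)$, we also have
\[
(1+|x|)^p\,|\chi(x)-\chi(y)|\le C_p(1+d(x,y))^p,
\]
so $[F,\chi]\xi\in\cS^k$ by \eqref{eq:haag}. This proves the claim.

Let $T=aF$ be given by Proposition~\ref{prop:gen}. If $f\in\cS^k$ and $af\in\cL_t$, then $af=aFw$. So $f=Fw$ and $\norm f_2\le C|af|_t$. Now apply Lemma~\ref{lem:decay}.
\end{proof}

\section{Small singular values}\label{sec:small}

Power bounds for the spectral measure of $|a|$ near zero are known as positivity of Novikov--Shubin invariants. They were conjectured by Lott and L\"uck \cite{LL}, hold over free groups \cite{Sa}, and fail over some solvable groups \cite{Gr}. We need such a bound for all $a-\lambda$ as $\lambda$ runs through a circle, so the point of the next theorem is its uniformity.

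\begin{Theorem}\label{thm:small}
Let $a$ be an injective $k\times k$ matrix with $|a|_t<\infty$. There are $\alpha,\gamma,C>0$ such that
\[
\tau\bigl(1_{[0,\eta]}(|a'|)\bigr)\le C\eta^\alpha
\qquad\text{for all $\eta>0$, whenever }|a'-a|_t\le\gamma .
\]
\end{Theorem}

If there were too many small singular values, we would obtain in the limit a solution of the kind excluded by the following lemma. Call $u$ \emph{tempered} if $b_n(u)$ grows at most polynomially.

\begin{Lemma}\label{lem:flux}
Let $a\in M_k(\cE)$ be injective, and let $u$ be tempered with $au=0$. If $[a,\chi]u\in a\cS^k$ for every cutoff $\chi$, then $u=0$.
\end{Lemma}

\begin{proof}
Choose $t$ with $|a|_{2t}<\infty$, and let $s$ be as in Corollary~\ref{cor:div}. The same corollary, with exponent $t/4$, shows that $af\mapsto f(e)$ is bounded on $\cL_{t/4}\cap a\cS^k$. By the Riesz representation theorem and translation, there is a matrix $E$ with $|E|_{-t/4}<\infty$ such that $f=E(af)$ whenever $f\in\cS^k$ and $af\in\cL_{t/4}$.

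We shall use the following fact. If $V,W\subseteq\Gamma$, $d_\eps(V,W)>0$, and $|A|_{r'}<\infty$, then for real $r<r'$
\begin{equation}\label{eq:HS}
1_VA1_W:\cL_{-r}\to\cL_r\quad\text{is Hilbert--Schmidt.}
\end{equation}
Indeed, $(x|y)$ is bounded on $V\times W$, so $|x|+|y|=|x^{-1}y|+O(1)$ there. By the bounded overlap of shadows, at most $C(1+|g|)$ such pairs satisfy $x^{-1}y=g$.

\emph{A Hilbert--Schmidt estimate.}
Fix $\phi\in\Phi$ and put $W_i=\{x:d_\eps(x,\supp\phi)\le i/100\}$. Let $\psi$ be a cutoff which is $0$ on $W_3$ and $1$ outside $W_4$. Let $X$ be the space of pairs $(g,h)$ such that $g\in\cL_{-t}$ is supported in $W_0$, $h\in\cS^k$, and
\[
w:=ag=ah\in\cL_t .
\]
Give $X$ the pre-Hilbert norm $(|g|_{-t}^2+|w|_t^2)^{1/2}$. By \eqref{eq:mult}, the map $(g,h)\mapsto h=Ew\in\cL_{-t/4}$ is bounded. By \eqref{eq:HS}, \eqref{eq:mult} and Lemma~\ref{lem:comm}, each of the following expressions in turn defines a Hilbert--Schmidt map on $X$:
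\begin{align*}
1_{W_1^c}w&=1_{W_1^c}\,a\,1_{W_0}g&&\in\cL_t,\\
1_{W_2^c}h&=1_{W_2^c}E1_{W_1}w+1_{W_2^c}E(1_{W_1^c}w)&&\in\cL_{-t/2},\\
a(\psi h)&=\psi w+[a,\psi](1_{W_2^c}h)-\psi\,a\,1_{W_2}h&&\in\cL_t .
\end{align*}
By Corollary~\ref{cor:div}, the map $(g,h)\mapsto\psi h\in\cL_s$ is Hilbert--Schmidt as well. Hence there is a function $\kappa_\phi\ge0$ on $\Gamma$ with
\begin{equation}\label{eq:kappa}
|\kappa_\phi|_s<\infty,\qquad|\psi(x)h(x)|\le\kappa_\phi(x)\,\norm{(g,h)}_X .
\end{equation}

\emph{Cutting $u$ along a sphere.}
Let $n\ge1$, order the set $\Phi\times S_n$, and put
\[
\chi_{\phi,v}=\phi^v\prod_{(\phi_1,v_1)<(\phi,v)}(1-\phi_1^{v_1}).
\]
Only boundedly many factors are not identically $1$ on $\supp\phi^v$, and for these $d(v,v_1)$ is bounded. So the families $(\chi_{\phi,v})_{v\in S_n}$ are admissible with a constant independent of $n$. The sum of all $\chi_{\phi,v}$ is $0$ at $e$, and it is $1$ at every $y$ with $|y|\ge n$.

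By hypothesis $a(\chi_{\phi,v}u)=[a,\chi_{\phi,v}]u=ah_{\phi,v}$ with $h_{\phi,v}\in\cS^k$. The function $(1-\sum\chi_{\phi,v})u+\sum h_{\phi,v}$ lies in $\ell^2$ and is killed by $a$. It therefore vanishes, and
\[
u(e)=-\sum_{\phi,v}h_{\phi,v}(e).
\]
Only terms with $\phi^v\ne0$ contribute. For these $\psi(v^{-1})=1$, and the translate by $v^{-1}$ of $(\chi_{\phi,v}u,h_{\phi,v})$ belongs to $X$. By \eqref{eq:kappa}, the Cauchy--Schwarz inequality and Lemma~\ref{lem:comm},
\[
|u(e)|\le\sum_{\phi,v}\kappa_\phi(v^{-1})\Bigl(|\chi_{\phi,v}u|_{-t,v}+\bigl|[a,\chi_{\phi,v}]u\bigr|_{t,v}\Bigr)\le Ce^{-sn}\beta_n(u).
\]
This tends to $0$ because $u$ is tempered. The hypotheses are translation invariant, so $u=0$.
\end{proof}

The next proof uses an approximate form of the identity $q[T,\chi]p=0$, valid when $qT=0$ and $Tp=0$. The same identity for derivations was used in \cite{MSW} to exclude zero divisors.

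\begin{proof}[Proof of Theorem~\ref{thm:small}]
Suppose that the assertion fails for $\alpha=\gamma=1/n$ and $C=kn$, for every $n$. We obtain matrices $a_n$ with $|a_n-a|_t\to0$ and numbers $\eta_n\to0$ such that the projections $q_n=1_{[0,\eta_n]}(|a_n^*|)$ satisfy
\[
m_n:=\tau(q_n)\ge\eta_n^{1/n},\qquad\norm{q_na_n}\le\eta_n .
\]
All limits below are taken along a fixed free ultrafilter. Call a sequence of nonnegative numbers \emph{negligible} if, for some $c>0$, it is at most $\eta_n^c$ on a set in the ultrafilter. This property survives sums, square roots and multiplication by $C/m_n$.

\emph{The limit module.}
Let $\cN$ be the set of all norm limits in $\cL_t$ of sequences $u_n$ for which $\norm{q_nu_n}_2$ is negligible. It is a translation invariant subspace which contains the columns of $a$. Let $T$ be a finite matrix over $\cN$. Then there are $T_n$ such that $|T_n-T|_t\to0$ and $\norm{q_nT_n}_2$ is negligible. We claim the following.
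\begin{itemize}
\item[$(*)$] Suppose that $|\xi_n-\xi|_{-t/2}\to0$, that $\norm{\xi_n}_2\le C/m_n$, and that $\norm{T_n\xi_n}_2$ is negligible. Then $[T,\chi]\xi\in\cN$ for every cutoff $\chi$.
\end{itemize}
Indeed, $u_n=[T_n,\chi]\xi_n$ converges to $[T,\chi]\xi$ in $\cL_t$ by Lemma~\ref{lem:comm}. In particular $\norm{u_n}$ is bounded along the ultrafilter. By H\"older's inequality,
\[
\norm{q_nu_n}_1\le\norm{q_nT_n}_2\norm{\chi\xi_n}_2+\norm{q_n}_2\norm{\chi T_n\xi_n}_2,
\]
which is negligible. Hence so is $\norm{q_nu_n}_2^2\le\norm{u_n}\,\norm{q_nu_n}_1$, and $(*)$ follows.

If $T$ has dense range and $\xi\in\ker T$, then by Lemma~\ref{lem:proj} we may take $\xi_n=(1-P_{T_n})\xi$ in $(*)$. Thus $\cN$ is a stable module. From now on $T$ is the matrix given by Proposition~\ref{prop:gen}, $N$ is the number of its columns, and $P=P_T$.

\emph{A square matrix.}
By density and functional calculus there is an orthogonal projection $\Pi\in M_N(\cE)$ with $\norm{\Pi-P}<1$. The matrix $Z=P\Pi P+1-P$ is invertible in $M_N(\cS)$, and
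\begin{equation}\label{eq:Z}
T\Pi Z^{-1}P=T .
\end{equation}
So $T\Pi$ has dense range. It is also injective on the range of $\Pi$, because $\norm{\Pi-P}<1$. Consequently the matrix
\[
B=\begin{pmatrix}0&T\Pi\\ \Pi T^*&1-\Pi\end{pmatrix}\in M_{k+N}(\cE)
\]
is injective.

\emph{A tempered solution.}
The polar decomposition of $T\Pi$ shows that $\Pi$ is equivalent to the $k\times k$ identity matrix. Since the von Neumann algebra of $\Gamma$ is finite, we can write $T_n\Pi=|(T_n\Pi)^*|\,V_n$ with $V_nV_n^*=1$ and $V_n^*V_n=\Pi$. The projections $p_n=V_n^*q_nV_n\le\Pi$ have trace $m_n$, and
\[
\norm{T_np_n}_2=\norm{q_nT_n\Pi}_2
\]
is negligible.

The matrices $O_n=p_n/m_n$ have $\norm{O_n}_1=1$. By duality, \eqref{eq:haag} gives $b_j(O_n)\le C(1+j)$ for all $j$. So they converge, in $|\cdot|_{-r}$ for every $r>0$, to a tempered matrix $O$ with $\Tr O(e)=1$. Let $\xi$ be a nonzero column of $O$, and let $\xi_n$ be the corresponding column of $O_n$. Then $T\xi=0$ and $\Pi\xi=\xi$ by \eqref{eq:mult}, and $(*)$ applies to these $\xi_n$.

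Thus $u=(0,\xi)$ is a nonzero tempered solution of $Bu=0$. Let $\chi$ be a cutoff. By $(*)$ and Proposition~\ref{prop:gen},
\[
T\chi\xi=[T,\chi]\xi=Tw\qquad\text{for some }w\in\cS^N.
\]
The function $y=(1-\Pi)\chi\xi=-[\Pi,\chi]\xi$ lies in $\cE^N$ by Lemma~\ref{lem:comm}, and $\Pi y=0$. Using \eqref{eq:Z} we obtain
\[
[B,\chi]u=B\chi u=\begin{pmatrix}T(w-y)\\y\end{pmatrix}
=B\begin{pmatrix}0\\ \Pi Z^{-1}P(w-y)+y\end{pmatrix}\in B\cS^{k+N}.
\]
This contradicts Lemma~\ref{lem:flux}.
\end{proof}

\section{The border of the spectrum}\label{sec:border}

Theorem~\ref{thm:small} bounds resolvents in $L^p$ for some small $p>0$, also at points of the spectrum. There is no Cauchy integral in such a space, and we use the following substitute. Recall that $\norm{\cdot}_p^p$ is subadditive for $p\le1$ \cite{FK}, and that $\Delta$ is multiplicative on the affiliated operators $x$ with $\tau(\log^+|x|)<\infty$ \cite{HS}.

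\begin{Lemma}\label{lem:cauchy}
Let $y\in M_k(C_r^*(\Gamma))$ have Brown measure supported in the closed unit disk, and let $0<p\le1$. If $\norm{(1-zy)^{-1}}_p\le K$ for $|z|=1$, then $\norm{y^n}_p^p\le(n+1)^{1-p}K^p$.
\end{Lemma}

\begin{proof}
For $|z|=1$, partial fractions give
\[
W(z):=(1-zy^{n+1})^{-1}y^n=\frac1{n+1}\sum_{\omega^{n+1}=z}\omega^{-n}(1-\omega y)^{-1}.
\]
Hence $\norm{W(z)}_p^p\le(n+1)^{1-p}K^p$.

For $\theta>0$ and $z\in\IC$ consider the row $G(z)=(1-zy^{n+1},\ y^n/\theta)$. It is right invertible, since $(1-zy^{n+1})+y^n\cdot zy=1$. The function $g(z)=\tau(\log G(z)G(z)^*)$ is therefore smooth. It is subharmonic, because
\[
\partial\bar\partial g=\tau\Bigl((GG^*)^{-1}G'\bigl(1-G^*(GG^*)^{-1}G\bigr)G'^*\Bigr)\ge0 .
\]
On the unit circle we have
\[
g(z)=2\log\Delta(1-zy^{n+1})+\tau\bigl(\log(1+\theta^{-2}|W(z)|^2)\bigr).
\]
The first term equals $2k\int\log|1-z\zeta^{n+1}|\,d\mu_y(\zeta)$. Its mean over the circle is $0$, since $|\zeta|\le1$ on the support of $\mu_y$. The sub-mean inequality thus reads
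\[
\tau\bigl(\log(1+\theta^{-2}|y^n|^2)\bigr)\le\int_{|z|=1}\tau\bigl(\log(1+\theta^{-2}|W(z)|^2)\bigr)\frac{|dz|}{2\pi}.
\]
Now integrate in $\theta$, using $\int_0^\infty\log(1+\theta^{-2}x^2)\,\theta^{p-1}d\theta=c_px^p$.
\end{proof}

\begin{Proposition}\label{prop:power}
Let $|a|_t<\infty$ and $r>0$, and suppose that $a$ has no eigenvalue of modulus $r$. There are $C,N,\gamma>0$ with the following property. If $|a'-a|_t\le\gamma$, $|r'-r|\le\gamma$ and $\supp\mu_{a'}\subseteq\{|\lambda|\le r'\}$, then $\norm{a'^n}\le Cn^Nr'^n$ for all $n\ge1$.
\end{Proposition}

\begin{proof}
Put $y=a'/r'$. Apply Theorem~\ref{thm:small} to the matrices $1-za/r$ with $|z|=1$, which form a compact set. If $\gamma$ is small, we obtain $p\in(0,1]$ and $K$, independent of $a'$ and $r'$, such that $\norm{(1-zy)^{-1}}_p\le K$ for $|z|=1$. By Lemma~\ref{lem:cauchy},
\[
\norm{y^n}_2^2\le\norm{y^n}^{2-p}\norm{y^n}_p^p\le Cn\norm{y^n}^{2-p}.
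\]
By \eqref{eq:mult} there is a uniform constant $L$ with $|y^n|_{t/2}\le L^n$. Split the sum \eqref{eq:haag} for $y^n$ at radius $Jn$, where $J$ is a large constant. This gives
\[
\norm{y^n}\le Cn^{3/2}\norm{y^n}_2+1\le Cn^2\norm{y^n}^{1-p/2}+1 .
\]
Hence $\norm{y^n}\le Cn^{4/p}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The von Neumann dimensions of the eigenspaces of a $k\times k$ matrix add up to at most $k$. So there are only countably many eigenvalues.

(i) Let $x\in M_k(\cE)$ and $r_0=\max\{|\lambda|:\lambda\in\supp\mu_x\}$. Proposition~\ref{prop:power} gives $\rho(x)\le r$ for all but countably many $r>r_0$. Thus $\rho(x)=r_0$.

For $\lambda\notin\sigma(a)$ we apply this to $x=(a-\lambda)^{-1}\in M_k(\cE)$. Its spectrum and Brown measure are the images of those of $a$ under $\zeta\mapsto(\zeta-\lambda)^{-1}$. Therefore
\begin{equation}\label{eq:dist}
\dist(\lambda,\sigma(a))=\dist(\lambda,\supp\mu_a).
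\end{equation}
By continuity this also holds for $\lambda\in\partial\sigma(a)$, which proves (i).

(ii) A connected set which avoids $\partial\sigma(a)$ lies either inside or outside $\sigma(a)$. Corollary~\ref{cor:L2} distinguishes the two cases.

(iii) The function $\log\Delta$ is the decreasing limit, as $\eta\to0$, of the norm continuous functions
\[
L_\eta(a')=\tfrac12\tau\bigl(\log(a'^*a'+\eta^2)\bigr).
\]
So $\Delta$ is upper semicontinuous, and hence continuous at $a$ if $a$ has a kernel. If $a$ is injective, we may assume $\alpha\le1$ in Theorem~\ref{thm:small}. Then $0\le L_\eta-\log\Delta\le C\eta^\alpha$ on a neighbourhood of $a$, and again $\Delta$ is continuous at $a$.

Applying this to $a-\lambda$, we see that the logarithmic potentials of $\mu_{a_n}$ converge pointwise to that of $\mu_a$. These measures are supported in a fixed disk. Along a weakly convergent subsequence the potentials converge in $L^1_{\mathrm{loc}}$ to the potential of the limit, so the limit is $\mu_a$.

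It follows that every point of $\supp\mu_a$ is a limit of points of $\sigma(a_n)$. On the other hand, $\sigma(a_n)$ eventually lies in any neighbourhood of $\sigma(a)$. The remaining assertions now follow from (i) and \eqref{eq:dist}.

(iv) By (iii) we may take $r=\rho(a)$ and $r'=\rho(a')$ in Proposition~\ref{prop:power}. This gives the bound on powers. Summing the Neumann series, we get
\[
\norm{(\lambda-a')^{-1}}\le C\min\bigl(1,|\lambda|-\rho(a')\bigr)^{-N-1}\qquad(|\lambda|>\rho(a')).
\]
Hence $\rho(a'')\le\rho(a')+C\norm{a''-a'}^{1/(N+1)}$ for all $a'$ and $a''$ near $a$.
\end{proof}

\section{Examples}\label{sec:ex}

\begin{Example}[Scalar operators]
Let $\Gamma$ be torsion-free and hyperbolic, for instance a surface group of genus at least two. By \cite[Theorem~A]{BMM}, every nonzero element of $\IC\Gamma$ is injective. So an element $a\in\IC\Gamma\setminus\IC1$ has no eigenvalues, and $\rho(a)\ge\Delta(a)>0$ by Theorem~\ref{thm:small}. Thus part (iv) of Theorem~\ref{thm:main} always applies. Together with \eqref{eq:haag} it gives
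\[
\rho(a)=\norm{a^n}_2^{1/n}+O\Bigl(\frac{\log n}n\Bigr),
\]
locally uniformly in the coefficients when the support is fixed.
\end{Example}

\begin{Example}[Semicircular variables]
Let $h$ be the sum of the two generators of the free group $\mathbf F_2$ and their inverses. Its distribution has density $2\sqrt{12-x^2}/(\pi(16-x^2))$. Near each edge, the mass between the edge and $x$ is the $3/2$-th power of an analytic local coordinate, as it is for the semicircle law. So the increasing function $F$ which makes $F(h)$ semicircular is analytic near $\sigma(h)$, and $F(h)\in\cE$.

Taking free copies, we see that Theorem~\ref{thm:main} covers all matrices built from free semicirculars and Haar unitaries by algebraic operations and holomorphic functional calculus. For scalar polynomials in semicirculars, part (i) is contained in \cite{CKMYZ}.
\end{Example}

\begin{Example}[The Heisenberg group]\label{ex:heis}
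Rapid decay alone does not suffice. Let $u$ and $v$ generate the discrete Heisenberg group, with $vu=uvz$ and $z$ central, and put $a=u(1+v)$. By amenability $\rho(a)=2$.

Disintegrate the trace over the spectrum of $z$. In the fibre $z=\zeta$ we have $a^n=u^n\prod_{j<n}(1+\zeta^jv)$. If $\zeta$ is not a root of unity, then the rotation by $\zeta$ is uniquely ergodic. The spectral radius in that fibre is therefore at most $\exp\int_0^1\log|1+e^{2\pi i\theta}|\,d\theta=1$. So $\mu_a$ is supported in the closed unit disk.
\end{Example}

Our last example shows that exact computation, which in \cite{Le} is done by elimination, is impossible on some hyperbolic groups. Norms in $C^*_r(\Gamma)$ can be computed to any precision \cite{Go}, and invertibility in the full $C^*$-algebra of a free group is decidable \cite{FNT}.

\begin{Proposition}
There is a hyperbolic group $\Gamma$ for which no algorithm decides, given $a\in\IZ\Gamma$, whether $0\in\sigma(a)$.
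\end{Proposition}

\begin{proof}
We follow the pattern of Rips's construction \cite{Ri}. Let $F$ be the free group on $x_1,\dots,x_8,c,d$, and put $w_m=\prod_{l=100m+1}^{100m+100}cd^l$. For $i=0,1$ define an endomorphism of $F$ by
\[
\theta_i(x_j)=x_jw_{10i+j},\qquad\theta_i(c)=w_{10i+9},\qquad\theta_i(d)=w_{10i+10}.
\]
The images of the generators are Nielsen reduced, so $\theta_i$ is injective. Hence $F$ embeds in the multiple HNN extension
\[
G=\langle F,y_0,y_1\mid y_ify_i^{-1}=\theta_i(f)\rangle .
\]
With $f$ running through the ten generators, this presentation satisfies $C'(1/6)$. So $\Gamma=G*\langle u\rangle$ is hyperbolic.

For a binary word $\omega=i_1\cdots i_r$, put $y_\omega=y_{i_1}\cdots y_{i_r}$ and $\theta_\omega=\theta_{i_1}\circ\dots\circ\theta_{i_r}$. Let $g,h:\{1,\dots,8\}^*\to\{0,1\}^*$ be homomorphisms. Post's correspondence problem asks whether $g$ and $h$ agree on some nonempty word. It is undecidable for this alphabet size \cite{MS}.

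Let $M_g\subseteq G$ be the monoid generated by $c$, $d$ and the elements $y_{g(j)}x_j$. If the $\gamma_i$ are positive words in $c$ and $d$, possibly empty, then
\[
\gamma_0\prod_{i=1}^n y_{g(j_i)}x_{j_i}\gamma_i
=\Bigl(\gamma_0\prod_{i=1}^n\theta_{g(j_1\cdots j_i)}(x_{j_i}\gamma_i)\Bigr)\,y_{g(j_1\cdots j_n)} .
\]
The group element determines both factors on the right, because $G$ retracts onto the free group on $y_0,y_1$. The first factor is a positive word in $F$. Its letters $x_j$ determine $j_1,\dots,j_n$, and then the injectivity of the $\theta_\omega$ determines the $\gamma_i$. Thus $M_g$ is free on the given generators, and so is $M_h$.

The two monoids have a common element with $n\ge1$ if and only if the problem has a solution. Necessity is clear from the formula. Conversely, let $j_1\cdots j_n$ be a solution. For each $i$, one of the words $g(j_1\cdots j_i)$ and $h(j_1\cdots j_i)$ extends the other by some word $\omega$. Define $\gamma_i$ by $x_{j_i}\gamma_i=\theta_\omega(x_{j_i})$ on the shorter side, and let it be empty on the longer side. The two products then agree.

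Put $\alpha_j=\frac3{20}$ for $j\le4$ and $\alpha_j=\frac1{20}$ for $j>4$, so that $\sum\alpha_j^2=\frac1{10}$. Let
\[
p=\frac{c+d}2+\sum_j\alpha_jy_{g(j)}x_j,\qquad q=\frac{c+d}2+\sum_j\alpha_jy_{h(j)}x_j .
\]
By freeness $\norm{p^n}_2^2=\norm{q^n}_2^2=(3/5)^n$. So $\rho(p),\rho(q)<1$ by \eqref{eq:haag}. The operators $(1-p)^{-1}$ and $(1-q)^{-1}$ have nonnegative coefficients, with supports $M_g$ and $M_h$. Each has squared $L^2$-norm $\frac52$, of which $2$ comes from their common part $(1-\frac{c+d}2)^{-1}$.

Hence $X=(1-p)^{-1}-(1-q)^{-1}$ satisfies $\tau(X)=0$ and $\norm X_2\le1$, with equality if and only if the problem has no solution. Now $u$ is a Haar unitary which is $*$-free from $X$. By \cite[Proposition~4.1]{HL} and \cite[Corollary~4.2]{Le}, we have $\rho(uX)=\norm X_2$, and the whole circle of this radius lies in $\sigma(uX)$. Therefore the element
\[
a=400\,(1-p)(u^{-1}-X)(1-q)=400\bigl((1-p)u^{-1}(1-q)-p+q\bigr)
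\]
of $\IZ\Gamma$ is invertible if and only if the problem has a solution.
\end{proof}

\end{document}
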